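# Companion Higgs bundles and the exact range of the Chen–Ngô conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Chen and Ngô conjectured that every spectral datum on a smooth projective variety comes from a $G$-Higgs bundle. We decide this for every connected reductive group and every dimension. It holds on all surfaces if and only if the simple factors of $G$ have type A and $\pi_0Z(G)$ has odd order. It holds in a dimension $d\ge3$ if and only if the simple factors have type $A_1$ and $Z(G)$ is connected. In particular, it fails for $\mathrm{GL}_3$ on a threefold.

## 1. Introduction

We work over $\mathbb C$. Let $G$ be a connected reductive group with maximal torus $T$, root system $\Phi$, Weyl group $W$ and centre $Z(G)$. A $G$-Higgs bundle on a smooth variety $X$ is a principal bundle $E$ with a section $\theta$ of $\operatorname{ad}E\otimes\Omega^1_X$ satisfying $\theta\wedge\theta=0$. Its joint eigenvalues form a *spectral datum*, that is, a section of $(\mathfrak t\otimes T^*X)/W\to X$. Chen and Ngô [CN, Conjecture 5.2] conjectured the following.

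> **CN$(G,d)$.** On every smooth connected projective variety of dimension $d$, every spectral datum for $G$ comes from a $G$-Higgs bundle.

No stability condition is imposed. The case $d=1$ is classical.

### Previous results

Song and Sun [SS] proved CN$(\mathrm{GL}_n,2)$, extending the generically regular case in [CN]. He and Liu [HL] proved CN$(\mathrm{GL}_2,d)$ for all $d$. Sheshmani, Wang and Xia [SWX] proved CN$(\mathrm{SL}_n,2)$ for odd $n$. There are also positive results for special varieties [CN, Hu, PW, SWX]; see Remark 4.4 concerning one of them.

He, Liu and Zhang [HLZ] disproved CN$(\mathrm{SL}_2,d)$ for $d\ge2$. For each $d\ge9$ they also disproved CN$(\mathrm{GL}_r,d)$ for some $r$ with $3\le r\le44$. They left open whether the conjecture for $\mathrm{GL}_r$ holds in low rank or low dimension.

### New results

**Theorem A.**

1. CN$(G,2)$ holds if and only if every simple factor of $G$ has type A and $\pi_0Z(G)$ has odd order.
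2. For $d\ge3$, CN$(G,d)$ holds if and only if every simple factor of $G$ has type $A_1$ and $Z(G)$ is connected.

Thus the conjecture fails on surfaces for all symplectic groups, for $\mathrm{SO}_n$ with $n\ge4$, for all exceptional groups, and for $\mathrm{SL}_n$ with $n$ even. For $\mathrm{GL}_r$ it holds exactly when $r\le2$ or $d\le2$.

Sufficiency is a modest extension of the positive results above. The main content is necessity, which follows from two constructions.

**Theorem B.** There is a surface $X$, the quotient of a product of two curves by a free action of $(\mathbb Z/2)^3$, with the following property. Every $G$ violating the condition in Theorem A(1) has a generically regular spectral datum on $X$ that comes from no Higgs bundle.

**Theorem C.** There are a smooth projective threefold $X$ and a point $p\in X$ with the following property. Every $G$ with a Levi subgroup of type $A_2$ has a generically regular spectral datum on $X$ that comes from no Higgs bundle on any neighbourhood of $p$.

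### Method

We start from the companion section of Hameister and Ngô [HN]. They take the structure sheaf of the spectral cover as the Higgs bundle, and obtain the tensors defining $G$ from the trace form and the different. On a curve this requires at most a square root of the canonical bundle.

In higher dimension, powers of the different still control the determinant, and this proves sufficiency (§3). But the square root need not exist, and the structure sheaf need not be locally free. We turn each defect into an obstruction to all Higgs bundles with the given datum. Theorem B comes from a curve whose symmetries preserve no square root of the canonical bundle, and indeed no point of a certain Hitchin fibre (§4). Theorem C comes from a cubic algebra with no rank one module that is free over the base (§§5–6).

## 2. Spectral data and reduction of structure group

A spectral datum is the same as a Galois-stable $W$-orbit of elements
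$$\alpha\in\mathfrak t\otimes\Omega^1_{\mathbb C(X)}\otimes\overline{\mathbb C(X)}$$
that are *integral*, meaning that their coefficients in local frames of $\Omega_X^1$ are integral over $\mathcal O_X$. We call $\alpha$ an *eigenform*. It is a regular section of $\mathfrak t\otimes\pi^*\Omega^1_X$ on some finite normal cover $\pi:Y\to X$.

Chen and Ngô use the image of $\mathfrak t^d/W$ under a finite injective polarization map. This gives the same sections over $X$, since $X$ is normal.

A Higgs bundle has this datum when $\theta(v)$ and $\alpha(v)$ have the same image in $\mathfrak c=\mathfrak t/W$ for all tangent vectors $v$. The datum is *generically regular* if $\beta(\alpha)\ne0$ for all $\beta\in\Phi$.

In the generically regular case, $E$ has a frame at the geometric generic point in which $\theta=\alpha$. Indeed, some $\theta(v)$ is regular semisimple, so we can conjugate $\theta$ into $\mathfrak t$. The tangent space is then the union of the finitely many subspaces $\{v:\theta(v)=w\alpha(v)\}$, so it equals one of them.

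**Lemma 2.1.** Let $H\supset T$ be a connected reductive subgroup of $G$. Let $\alpha$ be an eigenform of an $H$-spectral datum that is generically regular for $G$. Suppose that for each $\beta\in\Phi\setminus\Phi_H$, the zero locus of $\beta(\alpha)$ has codimension at least two. Then every $G$-Higgs bundle with eigenform $\alpha$ is induced from an $H$-Higgs bundle with eigenform $\alpha$.

*Proof.* Let $\mathfrak c_H^\circ\subset\mathfrak t/W_H$ be the locus where $\prod_{\beta\notin\Phi_H}\beta\ne0$, and let $\mathfrak h^\circ\subset\mathfrak h$ be its preimage. We recall why
$$G\times^H\mathfrak h^\circ\longrightarrow\mathfrak g\times_{\mathfrak c}\mathfrak c_H^\circ \tag{1}$$
is an isomorphism. For $s\in\mathfrak t\cap\mathfrak h^\circ$, the centralizer $Z_G(s)$ is connected and lies in $H$. By Jordan decomposition, (1) is therefore bijective. The stabilizer of $s$ in $W$ lies in $W_H$, so the target is étale over $\mathfrak g$. The source is étale over $\mathfrak g$ because $\operatorname{ad}x$ is invertible on $\mathfrak g/\mathfrak h$ for $x\in\mathfrak h^\circ$.

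Near any point outside a subset of codimension two, choose a vector field $v$ such that the class $[\alpha(v)]$ lies in $\mathfrak c_H^\circ$. By (1), the pair $(\theta(v),[\alpha(v)])$ defines a local section of $E/H$. Generically this section is the $H$-orbit of a frame in which $\theta=\alpha$, so it does not depend on $v$.

The local sections therefore glue. They extend over $X$ by Hartogs' theorem, since $G/H$ is affine. The field $\theta$ lies in the adjoint bundle of this reduction and has eigenform $\alpha$, because both statements hold generically. ∎

## 3. Existence

The determinant formula in the next proof appears, for surfaces, in [SWX, §3].

**Proposition 3.1.** Let $l$ be odd. Suppose that $\dim X=2$, or that $n=2$ and $l=1$. Every $\mathrm{SL}_n$-spectral datum on $X$ is the datum of a traceless rank $n$ Higgs bundle whose determinant is the $l$-th power of a line bundle.

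*Proof.* The Galois orbits on the $n$ entries of the eigenform, repeated according to multiplicity, define a finite cover $\pi:S\to X$ of degree $n$. Here $S$ is normal and possibly disconnected, and it carries a tautological section $\lambda$ of $\pi^*\Omega^1_X$.

Let $\mathfrak D$ be the different, as a Weil divisor, and put $V_e=\pi_*\mathcal O_S(e\mathfrak D)$ for $e\in\mathbb Z$. This sheaf is reflexive. Multiplication by $\lambda$ is a Higgs field on it with the given datum. Computing in codimension one gives
$$\det V_e=\det V_0\otimes\mathcal O_X(e\,\pi_*\mathfrak D).$$
The trace form identifies $V_1$ with $V_0^\vee$. Hence $\mathcal O_X(\pi_*\mathfrak D)=(\det V_0)^{-2}$, and
$$\det V_e=(\det V_0)^{1-2e}.$$

Take $1-2e=l$. On a smooth surface $V_e$ is locally free. If $n=2$ and $l=1$, then $V_0=\mathcal O_X\oplus\ker(\operatorname{tr})$ is locally free in any dimension, since a reflexive sheaf of rank one on $X$ is invertible. ∎

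*Proof of sufficiency in Theorem A.* Put $l=|\pi_0Z(G)|$, and consider
$$G_n=\{(g,z)\in\mathrm{GL}_n\times\mathbb G_m:\det g=z^l\}.$$
Its centre is $Z_n=\{(c,z):c^n=z^l\}$. We have $G_n=\mathrm{SL}_n\cdot Z_n$ and $\mathrm{SL}_n\cap Z_n=\mu_n$.

Let $\iota:\mathrm{SL}_n\to G$ be the simply connected cover of a simple factor. We claim that $\iota:\mu_n\to Z(G)$ extends to $Z_n$. Write $Z(G)\cong Z(G)^\circ\times\pi_0Z(G)$. The first component extends because $Z(G)^\circ$ is a torus and $Z_n$ is diagonalizable. With $m=\gcd(n,l)$, the second component factors through $\mu_n\to\mu_m$, $c\mapsto c^{n/m}$. This map extends by $(c,z)\mapsto c^{n/m}z^{-l/m}$.

Doing this for every factor gives a homomorphism $Z(G)^\circ\times\prod_iG_{n_i}\to G$. A spectral datum for $G$ consists of a central one-form and one datum for each $\mathrm{SL}_{n_i}$. Realize the central form on the trivial $Z(G)^\circ$-bundle, and realize the others by $G_{n_i}$-Higgs bundles using Proposition 3.1. The induced $G$-Higgs bundle has the required datum. ∎

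## 4. The surface

### 4.1. A root-theoretic criterion

Let $\gamma$ be a root that is long in its simple factor, and let $\Psi$ be the set of roots orthogonal to $\gamma$. Since $|\langle\beta,\gamma^\vee\rangle|\le1$ for $\beta\ne\pm\gamma$, the group
$$H=Z_G(\gamma^\vee(-1))^\circ$$
has root system $\{\pm\gamma\}\sqcup\Psi$.

**Lemma 4.1.** If $G$ violates the condition in Theorem A(1), then $\gamma$ can be chosen so that $\gamma^\vee(-1)$ is not a square in $Z(H)$.

*Proof.* Suppose some simple factor is not of type A, and let $\gamma$ be its highest root. The extended Dynkin diagram shows that exactly one simple root $\beta_0$ is not orthogonal to $\gamma$. We have $\langle\beta_0,\gamma^\vee\rangle=1$, so $\beta_0$ has coefficient two in $\gamma$. Every $z\in Z(H)$ therefore satisfies $\beta_0(z^2)=\gamma(z)=1$. But $\beta_0(\gamma^\vee(-1))=-1$.

Otherwise all factors have type A, and there is a nontrivial character $\chi:Z(G)\to\{\pm1\}$. The group $Z(G)$ is generated by $Z(G)^\circ$ and the centres of the simple factors. So for some factor $\iota:\mathrm{SL}_n\to G$, the integer $n$ is even and $\chi(\iota(c))=c^{n/2}$ for $c\in\mu_n$. Take $\gamma=e_1-e_2$ in this factor.

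If $n=2$, then $H=G$ and $\chi(\gamma^\vee(-1))=-1$, which suffices. If $n\ge4$, every element of $Z(H)$ has the form $z\,\iota(t)$, where
$$z\in Z(G),\qquad t=\operatorname{diag}(u,u,v,\dots,v),\qquad u^2v^{n-2}=1.$$
Suppose its square is $\gamma^\vee(-1)$. Projecting to $\mathrm{PGL}_n$ gives $u^2=-v^2$. It follows that $v^n=-1$ and $z^2\iota(v^2)=1$. Applying $\chi$ to the last equation gives $v^n=1$, a contradiction. ∎

Fix such a $\gamma$. Then $\gamma^\vee(-1)\neq1$, so the normal subgroup of $H$ generated by the root groups of $\pm\gamma$ is $\mathrm{SL}_2$. Choose a character $\epsilon:Z(H)\to\{\pm1\}$ with $\epsilon(\gamma^\vee(-1))=-1$. We obtain a well-defined homomorphism
$$\rho:N:=\mathrm{SL}_2\cdot Z(H)\longrightarrow\mathrm{SL}_2,\qquad gz\longmapsto\epsilon(z)g. \tag{2}$$

The quotient $\bar H=H/N$ is the adjoint group with root system $\Psi$. The subgroup $H'\subset H$ generated by the root groups of $\Psi$ centralizes $N$ and surjects onto $\bar H$.

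### 4.2. A Hitchin fibre without invariant points

Let $\Delta=(\mathbb Z/2)^3$. Choose ten distinct points of $\mathbb A^1$, labelled $z_1,z_2,z_3$ and $x_\delta$ for $\delta\in\Delta\setminus\{1\}$. The seven nontrivial elements of $\Delta$ have product $1$. So there is a connected $\Delta$-cover $F\to\mathbb P^1$ with monodromy $\delta$ at $x_\delta$ and no other branching.

The expression
$$q=\frac{(x-z_1)(x-z_2)(x-z_3)}{\prod_{\delta\ne1}(x-x_\delta)}\,dx^2$$
defines a $\Delta$-invariant holomorphic quadratic differential on $F$. Its zeros are simple and lie over the $z_i$. Every $\delta\ne1$ has a fixed point on $F$, and $q$ does not vanish there.

Let $F'\subset T^*F$ be the smooth connected spectral curve $\eta^2=q$. By a *$q$-bundle* we mean an $\mathrm{SL}_2$-Higgs bundle $(V,\phi)$ on $F$ with $\phi^2=q$. By [BNR], it is the direct image of a line bundle on $F'$. This line bundle determines its isomorphism class, and its only automorphisms are $\pm1$.

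**Lemma 4.2.** No $q$-bundle is isomorphic to all of its pullbacks under $\Delta$.

*Proof.* Suppose $(V,\phi)$ is. The lifts of elements of $\Delta$ to $V$ that preserve $\phi$ and the volume form constitute a central extension of $\Delta$ by $\{\pm1\}$.

Let $\tilde\delta$ lift $\delta\ne1$, and let $y$ be a fixed point of $\delta$. Since $\delta$ acts by $-1$ on $T_yF$, the element $\tilde\delta_y\in\mathrm{SL}(V_y)$ anticommutes with $\phi_y$. As $q(y)\ne0$, it exchanges the two eigenlines of $\phi_y$. So it has trace zero, and $\tilde\delta^2=-1$.

Let $a,b,c$ lift a basis of $\Delta$. The relations $a^2=b^2=(ab)^2=-1$ show that $a$ and $b$ anticommute. Likewise $a$ and $c$ anticommute, so $a$ commutes with $bc$. Then $(abc)^2=a^2(bc)^2=1$, although $abc$ lifts a nontrivial element. This is a contradiction. ∎

**Lemma 4.3.** Let $\tilde B$ be a smooth connected projective curve. For a very general choice of the ten points, every morphism from $\tilde B$ to $\operatorname{Pic}F'$ or to $\operatorname{Pic}F$ is constant.

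*Proof.* The curve $F'$ is a $(\mathbb Z/2)^4$-cover of $\mathbb P^1$. Its Jacobian is therefore isogenous to the product of the Jacobians of the intermediate double covers. Each of these is branched over a subset of the ten points. Those of positive genus are thus very general elliptic or hyperelliptic curves, and their Jacobians are simple (see [Za]).

By Torelli's theorem, only countably many curves have Jacobian isogenous to a factor of $J(\tilde B)$. Hence $\operatorname{Hom}(J(\tilde B),J(F'))=0$ for a very general choice. Finally, $J(F)$ is an isogeny factor of $J(F')$. ∎

### 4.3. The spectral datum

Fix a curve $C$ of genus two and a connected étale $\Delta$-cover $B\to C$.

Write $\mathfrak t=\mathfrak t_1\oplus\mathbb C\gamma^\vee$, where $\mathfrak t_1=\ker\gamma$. Then $W_H=W_\Psi\times\{\pm1\}$. The bundle $(\mathfrak t_1\otimes K_C)/W_\Psi$ is a direct sum of positive powers of $K_C$, so it is globally generated. Choose a general section and pull it back to $B$. Let $\tilde B$ be the normalization of an irreducible component of its preimage in $\mathfrak t_1\otimes K_B$.

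The curve $\tilde B$ is finite over $B$ and carries a tautological section $\xi$ of the pullback of $\mathfrak t_1\otimes K_B$. It has two properties:

- **(i)** The section $\prod_{\beta\in\Psi}\beta(\xi)$ of $K_B^{|\Psi|}$ has only simple zeros on $B$.
- **(ii)** We have $\beta(\xi)\ne0$ for every root $\beta\ne\pm\gamma$.

Property (i) follows from Bertini's theorem, since the discriminant in $\mathfrak t_1/W_\Psi$ is reduced. Property (ii) holds because these roots are nonzero on $\mathfrak t_1$.

There are only countably many groups $G$ up to isomorphism. Make the above choices for each $G$ covered by Lemma 4.1, and then choose $F$ so that Lemma 4.3 holds for all the resulting curves $\tilde B$. Put
$$X=(B\times F)/\Delta.$$
The diagonal action is free, so $X$ is a smooth projective surface.

On the finite cover $\tilde B\times F'$ of $X$, put
$$\alpha=\xi+\gamma^\vee\otimes\eta.$$
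Its class modulo $W_H$ is defined on $B\times F$ and is $\Delta$-invariant. Thus $\alpha$ defines an $H$-spectral datum on $X$, and hence a $G$-spectral datum. By (ii) it is generically regular.

### 4.4. Proof of Theorem B

Suppose that a $G$-Higgs bundle on $X$ has eigenform $\alpha$.

**Step 1: reduction to $H$.** For $\beta\notin\Phi_H$ we have $\beta(\alpha)=\beta(\xi)\pm\eta$. The two terms lie in the complementary summands $K_B$ and $K_F$ of the cotangent bundle. So $\beta(\alpha)$ has only finitely many zeros, and Lemma 2.1 gives a reduction to $H$.

Let $(E,\theta_B+\theta_F)$ be the pullback of this $H$-Higgs bundle to $B\times F$. In a suitable generic frame, $\theta_B=\xi$ and $\theta_F=\gamma^\vee\otimes\eta$. Hence $\theta_F$ takes values in the ideal $\mathfrak{sl}_2\subset\mathfrak h$ and satisfies $\theta_F^2=q$.

**Step 2: the $\bar H$-bundle $\bar E=E/N$ becomes trivial on $U\times F$ for some dense open $U\subset\tilde B$.** We may assume $\Psi\ne\emptyset$. Let $\psi$ be the field on $\bar E$ induced by $\theta_B$.

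First, $\psi$ is everywhere regular. The discriminant of $x\in\bar{\mathfrak h}$ is the sum of the principal minors of $\operatorname{ad}x$ of size $|\Psi|$. At a nonregular element, $\operatorname{ad}x$ has rank at most $|\Psi|-2$, so the discriminant vanishes to order at least two. This is excluded by (i).

Over the regular locus, the Grothendieck–Springer resolution is the base change of $\bar{\mathfrak t}\to\bar{\mathfrak t}/W_\Psi$ (see [DG]). So on $\tilde B\times F$, the bundle $\bar E$ has a Borel reduction containing $\psi$, in which the diagonal part of $\psi$ is the image of $\xi$. For each simple root $\beta$ of $\Psi$, let $L_\beta$ be the associated line bundle.

The section $\beta(\xi)$ has a zero $s_0\in\tilde B$, since $\deg K_B>0$. The Borel subgroup acts on the projective line of Borel subgroups in the minimal parabolic of $\beta$. It acts through the affine group, whose Lie algebra is an extension of $\mathbb C$, given by $\beta$, by the root space of $\beta$. Along $\{s_0\}\times F$, the image of $\psi$ in this Lie algebra is therefore a section of $L_\beta$. This section vanishes nowhere, because a regular element lies in only finitely many Borel subalgebras.

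Thus $L_\beta$ is trivial on $\{s_0\}\times F$. By Lemma 4.3 it is trivial on every $\{s\}\times F$, so it is pulled back from $\tilde B$.

Choose $U$ on which all $L_\beta$ are trivial and the discriminant does not vanish. Over $U\times F$, the frames in which $\psi$ equals its diagonal part reduce the Borel bundle to the maximal torus of $\bar H$. Since $\bar H$ is adjoint, the simple roots form a basis of the characters of this torus. So the reduction is trivial.

**Step 3: an invariant $q$-bundle.** Let $b\in B$ lie in the image of $U$. A section of $\bar E$ over $\{b\}\times F$ reduces $E|_{\{b\}\times F}$ to $N$. Applying (2) to this reduction and to $\theta_F$ gives a $q$-bundle $\mathcal Q_b$.

Its isomorphism class does not depend on the section. Two sections differ by a constant element of $\bar H$, since $F$ is projective. Lift this element to $H'$. As $H'$ centralizes $N$, right translation by the lift is an isomorphism of the two $N$-bundles preserving $\theta_F$.

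By Step 2, the $\mathcal Q_b$ form an algebraic family over $U$. Their spectral line bundles give a morphism $U\to\operatorname{Pic}F'$. It extends to $\tilde B$ and is constant by Lemma 4.3. So all $\mathcal Q_b$ are isomorphic to a single $q$-bundle $\mathcal Q$.

Choose $b$ whose whole $\Delta$-orbit lies in the image of $U$. Since $(E,\theta)$ is pulled back from $X$, we have $\delta^*\mathcal Q_{\delta b}\cong\mathcal Q_b$. Hence $\delta^*\mathcal Q\cong\mathcal Q$ for all $\delta$, contradicting Lemma 4.2. ∎

**Remark 4.4.** For $\mathrm{Sp}_4$ there is also a local obstruction, because the companion form can have the wrong symmetry. Let $q_i=\eta_i^2$ be quadratic differentials with simple zeros on curves $C_1,C_2$ of genus at least two. The four forms $\pm\eta_1\pm\eta_2$ define an $\mathrm{Sp}_4$-datum on $C_1\times C_2$.

Near a point where both vanish, write $q_1=x\,dx^2$ and $q_2=y\,dy^2$. A Higgs field $u\,dx+v\,dy$ with this datum satisfies $u^2=x$ and $v^2=y$. The bundle is then a free module of rank one over $\mathbb C\{u,v\}$, with fibre $\mathbb C[u,v]/(u^2,v^2)$.

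Suppose $u$ and $v$ are skew for an alternating form $\omega$ on this fibre. Then $uv$ is orthogonal to the ideal $(u,v)$. Also $\omega(uv,1)=\omega(1,uv)$, so $\omega(uv,1)=0$. Hence $\omega$ is degenerate. This contradicts the assertion in [SWX] that the conjecture holds for $\mathrm{Sp}_{2n}$ on products of curves. We do not use that assertion.

## 5. A cubic algebra with no companion matrices

Let $R=\mathbb C[x_1,x_2,x_3]$, with completion $\hat R$ at the origin.

**Proposition 5.1.** There is a normal graded domain $A$ with $A_0=\mathbb C$, finite of degree three over $R$, that admits no $R$-algebra homomorphism $A\to\operatorname{Mat}_3(\hat R)$.

Equivalently, the completion of $A$ has no maximal Cohen–Macaulay module of rank one. Other rings without such modules are known [Ma]. Cones without Cohen–Macaulay modules of any rank are the subject of the recent preprints [An, Ch], and our use of Chern characters is in their spirit. The point here is that the degree is three. Modifications along an exceptional divisor, as used below, are studied in [CS].

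Let $\tilde Z$ be the blow-up of the closed point of $\operatorname{Spec}\hat R$. Let $P\cong\mathbb P^2$ be the exceptional divisor and $I$ its ideal, so that $I|_P=\mathcal O(1)$. For a bundle $V$ of rank $r$ on $P$, put
$$\kappa(V)=2r\operatorname{ch}_2(V)-c_1(V)^2.$$

**Lemma 5.2.** If a vector bundle $\mathcal V$ on $\tilde Z$ is trivial on $\tilde Z\setminus P$, then $\kappa(\mathcal V|_P)\ge0$.

*Proof.* Identify $\mathcal V$ with $\mathcal T=\mathcal O^r$ off $P$. The images $\mathcal F^j$ of $\mathcal T\cap I^j\mathcal V$ in $\mathcal T|_P$ form a finite decreasing filtration, with quotients
$$Q_j=\frac{\mathcal T\cap I^j\mathcal V}{(I\mathcal T\cap I^j\mathcal V)+(\mathcal T\cap I^{j+1}\mathcal V)}.$$
Exchanging $\mathcal T$ and $\mathcal V$ gives a filtration of $\mathcal V|_P$ with quotients $Q_j\otimes I^{-j}=Q_j(-j)$.

Let $r_j$ and $d_j$ be the rank and degree of $Q_j$. Since $\sum_j\operatorname{ch}(Q_j)=r$, we get
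$$c_1(\mathcal V|_P)=-\sum jr_j,\qquad \operatorname{ch}_2(\mathcal V|_P)=\tfrac12\sum j^2r_j-\sum jd_j.$$
Summation by parts gives $\sum jd_j=\sum\deg\mathcal F^j$. This is at most zero, because each $\mathcal F^j$ is a subsheaf of a trivial bundle. By the Cauchy–Schwarz inequality,
$$\kappa(\mathcal V|_P)\ge r\sum j^2r_j-\Big(\sum jr_j\Big)^2\ge0.\qquad\blacksquare$$

*Proof of Proposition 5.1.* Define a rank two bundle $\mathcal E$ on $\mathbb P^2$ by
$$0\to\mathcal O(-1)^2\to\mathcal O^4\to\mathcal E\to0,$$
where the first map has columns $(x_1,x_2,x_3,0)$ and $(0,x_1,x_2,x_3)$. With $h$ the hyperplane class, the dual sequence gives
$$H^1(\mathcal E^\vee(-2))=0,\qquad \operatorname{ch}\mathcal E^\vee(-1)=2-4h+2h^2,\qquad \operatorname{ch}\mathcal E^\vee(-3)=2-8h+14h^2. \tag{3}$$

Let $\zeta$ be the hyperplane class of $\mathbb P^3$. The bundle of rank one quotients $\mathbb P(\mathcal E)\subset\mathbb P^2\times\mathbb P^3$ is a complete intersection of two divisors of class $h+\zeta$. Let $\Sigma\subset\mathbb P(\mathcal E)$ be a very general member of the very ample system $|h+3\zeta|$. Its class in $\mathbb P^2\times\mathbb P^3$ is $(h+\zeta)^2(h+3\zeta)$, so on $\Sigma$ we have
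$$h^2=3,\qquad h\zeta=7,\qquad\zeta^2=5,\qquad K_\Sigma=\zeta.$$

The bundle $\operatorname{Sym}^3(\mathcal E)(1)$ is globally generated of rank four, so a general section vanishes nowhere. Hence $\pi:\Sigma\to\mathbb P^2$ is finite and flat of degree three. The ideal sequence of $\Sigma$, relative duality and the trace give
$$\pi_*\mathcal O_\Sigma=\mathcal O\oplus\mathcal E^\vee(-3),\qquad\omega_\pi=\mathcal O(\zeta+3h).$$

We use Moishezon's Noether–Lefschetz theorem [Mo]: if $\Sigma$ is a very general member of a very ample complete linear system on a smooth projective threefold $Y$, and $h^{2,0}(\Sigma)>h^{2,0}(Y)$, then $\operatorname{Pic}Y\to\operatorname{Pic}\Sigma$ is an isomorphism. Here $h^{2,0}(\mathbb P(\mathcal E))=0$ and $K_\Sigma$ has sections. So $\operatorname{Pic}\Sigma=\mathbb Zh\oplus\mathbb Z\zeta$.

For $V_j=\pi_*\mathcal O(j\zeta)$, Grothendieck–Riemann–Roch gives
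$$c_1(V_j)=7j-8,\qquad\operatorname{ch}_2(V_j)=14+\tfrac12\,j\zeta\cdot(j\zeta-\zeta-3h)=14-13j+\tfrac52j^2.$$
Therefore
$$\kappa(V_j)=20-34j(j-1). \tag{4}$$

Let $A=\bigoplus_{n\ge0}H^0(\Sigma,nh)$. Its completion $\hat A=A\otimes_R\hat R$ is a domain of degree three over $\hat R$. Let $\tilde S$ be the base change to $\hat R$ of the total space of $\mathcal O_\Sigma(-h)$. This is a regular scheme, finite and flat over $\tilde Z$. The preimage of $P$ is $\Sigma$, and $\tilde S\setminus\Sigma$ is the punctured spectrum of $\hat A$.

Suppose a homomorphism $A\to\operatorname{Mat}_3(\hat R)$ exists. Then $\hat R^3$ is a maximal Cohen–Macaulay $\hat A$-module of rank one. It is invertible on $\tilde S\setminus\Sigma$, and extends to a line bundle on $\tilde S$. The direct image $\mathcal V$ of this line bundle is a vector bundle on $\tilde Z$ that is trivial off $P$.

After twisting by a power of $I$, we have $\mathcal V|_P\cong V_j$ for some $j$. Lemma 5.2 and (4) force $j\in\{0,1\}$. Since $V_1^\vee\cong V_0(3)$, we may dualize and twist if necessary to arrange that
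$$\mathcal V|_P\cong\mathcal O\oplus\mathcal E^\vee(-3).$$

By (3), $H^1(\mathcal V|_P(1))=0$. So the section $(1,0)$ lifts to a section $s$ of $\mathcal V/I^2\mathcal V$. Let $\mathcal V'\subset\mathcal V$ be the preimage of the submodule generated by $s$. Locally, extend a lift of $s$ to a basis $s,v_2,v_3$ of $\mathcal V$, and let $y$ generate $I$. Then $s,y^2v_2,y^2v_3$ is a basis of $\mathcal V'$.

So $\mathcal V'$ is a vector bundle, trivial off $P$, and there is an exact sequence
$$0\to\mathcal E^\vee(-1)\to\mathcal V'|_P\to\mathcal O\to0.$$
By (3), $\kappa(\mathcal V'|_P)=12-16<0$. This contradicts Lemma 5.2. ∎

## 6. The threefold

We now realize $S=\operatorname{Spec}A$ as the germ of a normalized spectral cover. Following [HLZ], we use an exact form divisible in a suitable sense by the branch equation, and remove poles by Kawamata's covering trick. The construction in [HLZ] adds variables and may double the rank. The version below preserves both dimension and rank.

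### 6.1. The local eigenform

Let $t\in R$ be a reduced equation of the branch locus of $S\to\mathbb A^3$. Near a general point of $\{t=0\}$, take $t$ as one of three analytic coordinates. There $S$ is a disjoint union of sheets $t=u^e$, and the fibre algebra is $\prod\mathbb C[u]/(u^e)$.

Choose $g\in A$ with the following properties.

- **(a)** It generates the fibre algebra at a general point of each component of $\{t=0\}$.
- **(b)** The function $g(s)-g(s')$ has smooth zero scheme on the smooth variety $\{(s,s')\in S\times_{\mathbb A^3}S:\ t\ne0,\ s\ne s'\}$.

A general element of a large enough finite-dimensional subspace of $A$ will do. For (a), let the subspace surject onto one such fibre algebra for each component. For (b), let it separate points of $S$ and apply Bertini's theorem.

Put $f=tg$. Let $\mathcal R=\mathbb C\{x_1,x_2,x_3\}$, and let $\mathcal A=A\otimes_R\mathcal R$ be the analytic local ring of $S$ at its vertex.

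**Lemma 6.1.** Let $\ell(z)=z+O(z^2)$ be a convergent power series, and put $\varphi=\ell(f)$. The derivatives $\varphi_j=\partial\varphi/\partial x_j$ lie in $\mathcal A$. The subalgebra $\mathcal A'=\mathcal R[\varphi_1,\varphi_2,\varphi_3]$ equals $\mathcal A$ outside a subset of codimension at least two.

*Proof.* The derivations $t\,\partial/\partial x_j$ are regular on each sheet $t=u^e$ and on the étale locus. By normality they preserve $A$. Hence $\partial f/\partial x_j\in A$, and $\varphi_j\in\mathcal A$.

On a sheet $t=u^e$, write $g=\sum g_iu^i$, where the $g_i$ are functions of the other two coordinates. Then
$$\frac{\partial\varphi}{\partial t}\equiv\sum_i\Big(1+\frac ie\Big)g_iu^i\pmod t.$$
An element generates $\prod\mathbb C[u]/(u^e)$ exactly when its constant terms are distinct and its linear term is nonzero in each factor with $e>1$. By (a), $\partial\varphi/\partial t$ generates the fibre algebra. By Nakayama's lemma, $\mathcal A'=\mathcal A$ at general points of $\{t=0\}$.

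Where $t\ne0$, equality holds exactly when $d\varphi$ takes distinct values on the three sheets. Suppose this fails along an irreducible hypersurface germ not contained in $\{t=0\}$. Over it lies an irreducible germ $Z\subset S\times_{\mathbb A^3}S$, not contained in the diagonal, along which the differential of $\varphi(s)-\varphi(s')$ vanishes.

This function is constant on $Z$. The constant is zero, because $S$ has only one point over the origin. So the function vanishes together with its differential at a general point of $Z$. But it equals $t\,(g(s)-g(s'))$ times a unit, which contradicts (b). ∎

### 6.2. Compactification

Let $\Gamma$ be an elliptic curve, and let $w:\Gamma\to\mathbb P^1$ have a simple zero at a point $o$. Normalize a nonzero holomorphic form $\omega$ on $\Gamma$ so that $\omega=d(\ell(w))$ near $o$, with $\ell(z)=z+O(z^2)$.

The map $\Gamma\times\operatorname{Sym}^3\Gamma\to\mathbb P^1\times\operatorname{Sym}^3\mathbb P^1$ induced by $w$ is étale at $(o,3o)$. Pull it back along the map $\mathbb A^3\to\mathbb P^1\times\operatorname{Sym}^3\mathbb P^1$ given by $x_1$ and the characteristic polynomial of $f$. We obtain a connected étale neighbourhood $(U,p)\to(\mathbb A^3,0)$ and a morphism
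$$(e_0,\ e_1+e_2+e_3):U\to\Gamma\times\operatorname{Sym}^3\Gamma.$$

The individual maps $e_i$ are defined over a Galois extension $L/\mathbb C(U)$ of degree at most six. Put $\alpha_i=e_i^*\omega$. The Galois group fixes $\alpha_0$ and permutes $\alpha_1,\alpha_2,\alpha_3$.

Near $p$ we have $\alpha_0=d(\ell(x_1))$, and $\alpha_1,\alpha_2,\alpha_3$ are the three branches of $d\varphi$. By Lemma 6.1 these forms are integral at $p$. Shrink $U$ so that it is affine and they are integral on $U$.

Let $X_0$ be a smooth projective compactification of $U$ with simple normal crossing boundary $D$. Choose finitely many rational functions, all units at $p$, such that each component of $D$ has one of them as a local equation near each of its points. This is possible because a line bundle on $X_0$ is trivial on some neighbourhood of any two points.

Normalize $X_0$ in the field generated by sixth roots of these functions. Let $X$ be a projective resolution of the result that is an isomorphism over the smooth locus. Then $X\to X_0$ is étale over $p$. We denote a point above $p$ by $p$ again.

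**Lemma 6.2.** The forms $\alpha_i$ are integral on $X$.

*Proof.* Only points over $D$ need checking. Near a point of $D$, take coordinates $t_1,t_2,t_3$ with $D=\{t_1\cdots t_k=0\}$, where $t_1,\dots,t_k$ are among the chosen functions. Write $\alpha_i=\sum c_j\,dt_j$.

On the normalization of $X_0$ in $L$, the map $e_i$ is defined in codimension one, so $\alpha_i$ is a regular one-form in codimension one. Hence $c_j$ is regular for $j>k$. For $j\le k$, it has poles only over $t_j=0$, of order at most $e-1$, where $e\le6$ is the ramification index. Since $5e-6(e-1)\ge0$, the function $t_j^5c_j^6$ is regular, and so is integral over $\mathcal O_{X_0}$.

On $X$ we have $t_j=u_j^6$ with $u_j$ regular. Thus $c_j\,dt_j=6u_j^5c_j\,du_j$. The coefficient $u_j^5c_j$ is integral, since its sixth power is $t_j^5c_j^6$. ∎

### 6.3. Proof of Theorem C

Let $M\supset T$ be a Levi subgroup with Lie algebra $\mathfrak z\oplus\mathfrak{sl}_3$, where $\mathfrak z$ is its centre. Choose $\lambda\in\mathfrak z$ with $\beta(\lambda)\ne0$ for all $\beta\notin\Phi_M$. Put $\bar\alpha=\frac13(\alpha_1+\alpha_2+\alpha_3)$ and
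$$\alpha=\lambda\otimes\alpha_0+\operatorname{diag}(\alpha_1-\bar\alpha,\ \alpha_2-\bar\alpha,\ \alpha_3-\bar\alpha).$$
By Lemma 6.2, this defines a spectral datum on $X$ for $M$, and hence for $G$.

The three branches of $d\varphi$ agree at $p$, so $\alpha(p)=\lambda\otimes dx_1$. Thus $\beta(\alpha)$ has no zeros over a neighbourhood of $p$ when $\beta\notin\Phi_M$. The three branches are generically distinct by Lemma 6.1, so the datum is generically regular.

Suppose a $G$-Higgs bundle near $p$ has this datum. After shrinking the neighbourhood, Lemma 2.1 reduces it to $M$. Trivialize it analytically, project the Higgs field to $\mathfrak{sl}_3$, and add the scalar form $\bar\alpha$. This gives commuting matrices $\theta_1,\theta_2,\theta_3\in\operatorname{Mat}_3(\mathcal R)$ whose joint eigenvalues are the three branches of $(\varphi_1,\varphi_2,\varphi_3)$.

These matrices are generically simultaneously diagonalizable, so they satisfy every polynomial relation over $\mathcal R$ satisfied by the $\varphi_j$. Hence $\varphi_j\mapsto\theta_j$ defines a homomorphism $\mathcal A'\to\operatorname{Mat}_3(\mathcal R)$. By Lemma 6.1 and Hartogs' theorem, it extends to $\mathcal A$. This contradicts Proposition 5.1. ∎

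## 7. End of the proof of Theorem A

Sufficiency was proved in §3, and Theorem B gives necessity for $d=2$.

A counterexample on $X$ pulls back to one on $X\times\mathbb P^m$, since a Higgs bundle with the pulled-back datum could be restricted to $X\times\{\mathrm{pt}\}$.

Now suppose CN$(G,d)$ holds for some $d\ge3$. By Theorem B, all simple factors have type A and $\pi_0Z(G)$ has odd order. By Theorem C, all of them have type $A_1$. Then $\pi_0Z(G)$ is a quotient of a product of copies of $\mu_2$. Having odd order, it is trivial. ∎
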